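\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{\mathsf d}
\newcommand{\f}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\MCP}{\mathsf{MCP}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}
\title{Rectifiability of measure contraction spaces below the Heisenberg threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an essentially non-branching, infinitesimally Hilbertian $\MCP(K,N)$ space is rectifiable, with Euclidean tangents almost everywhere, if $N<4$, or if $N<5$ and its Nagata dimension is at most three. The Heisenberg group shows that the bound $5$ is optimal. Nothing is assumed on the density of the measure or on the tangents.
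\end{abstract}
\maketitle

\section{Introduction}

A basic question on synthetic Ricci curvature bounds is whether they force a space to be Euclidean at small scales. For the measure contraction property the answer is negative in general. The Heisenberg group is essentially non-branching, infinitesimally Hilbertian and purely unrectifiable, and it satisfies $\MCP(0,N)$ exactly when $N\ge5$ \cite{J}. Among non-abelian sub-Riemannian Carnot groups no smaller $N$ occurs \cite{Riz}. It is natural to ask whether $5$ remains the threshold when no group structure or smoothness is given.

Rectifiability has been established
\begin{itemize}
\item[-] by Mondino and Naber \cite{MN} for $\mathsf{RCD}(K,N)$ spaces;
\item[-] by Magnabosco, Mondino and Rossi \cite{MMR,MR} for $\mathsf{CD}(K,N)$ spaces and non-collapsed $\MCP(K,N)$ spaces, assuming unique tangents and positive finite densities;
\item[-] by Li \cite{Li} for $\MCP(K,N)$ spaces with finite upper $N$-density.
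\end{itemize}
The first result rests on the splitting theorem, which fails under $\MCP$. The $\MCP$ results among the others need $N$ to equal the dimension of the measure. This note treats possibly collapsed $\MCP$ spaces. Recall that the Nagata dimension lies between the topological and the Assouad dimension \cite{LS,LR}.

\begin{theorem}\label{T:main}
Let $(X,\sfd,\mm)$ be an essentially non-branching, infinitesimally Hilbertian $\MCP(K,N)$ space. Assume that
\begin{enumerate}
\item $N<4$, or
\item $N<5$ and the bounded subsets of $X$ have Nagata dimension at most $3$.
\end{enumerate}
Then $\mm$-almost all of $X$ is covered by Borel sets $U_i$ such that $U_i$ is bi-Lipschitz to a subset of $\R^{n_i}$ and $\mm\llcorner U_i\ll\mathcal H^{n_i}$. At $\mm$-a.e.\ point of $U_i$ the only tangent is Euclidean $\R^{n_i}$ with a multiple of the Lebesgue measure.
\end{theorem}

The Heisenberg group has Nagata dimension $3$ \cite{LR}, so (2) is sharp. The theorem falls short of the full question: for $4\le N<5$, the case of tangents of topological dimension four is left open.

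The starting point is the density bound of Cavalletti and Mondino \cite{CM} for transport to an arbitrary second marginal. It shows that a Cheeger chart of $X$ is still a chart on the tangents. There, straight lines of $\R^n$ lift uniquely (Section \ref{S:lines}). A priori the resulting flows are only H\"older, and they need not preserve Sobolev functions; Section \ref{S:inv} deals with this difficulty. The threshold $5=2+3$ enters twice, through an inequality with constant $N-2$ between an endpoint value and a variance. The Appendix shows that no non-constant real function satisfies this inequality with a constant less than $3$.

Lines in blow-ups of charts were studied in \cite{CKS,CR}. The use of the weak Harnack inequality on excess functions comes from \cite{CN}, and non-branching in $\mathsf{RCD}$ spaces is due to Deng \cite{D}. Proposition \ref{P:comp} is related to the Mosco convergence results of \cite{NRV,ANRV}. Section \ref{S:main} uses De Giorgi's excess-decay scheme.

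\section{Preliminaries}

Throughout, $X$ is a proper, geodesic, essentially non-branching, infinitesimally Hilbertian $\MCP(K,N)$ space with $\operatorname{supp}\mm=X$. We write $\sfd_x=\sfd(x,\cdot)$.

By \cite[Theorem 1.1]{CM}, if $\mu_0\le A\mm$ and $\mu_0,\mu_1$ are supported in a set of diameter $R$, then the $W_2$-geodesic between them is unique and
\begin{equation}\label{E:CM}
\mu_t\le(1-t)^{-N}e^{Rt\sqrt{(N-1)K^-}}A\,\mm .
\end{equation}
If also $\mu_1\le A\mm$, the bound applies from both ends. This is the only use of essential non-branching. It yields a local $(1,1)$-Poincar\'e inequality \cite{Raj}. So Cheeger's theory \cite{Ch} applies: $X$ is covered a.e.\ by charts in which Lipschitz functions are a.e.\ differentiable, and $|\nabla u|=\Lip u$ a.e.

We write $\Delta u\le f$ if $-\int\langle\nabla u,\nabla\psi\rangle\le\int f\psi$ for all compactly supported Lipschitz $\psi\ge0$. Taking $\mu_1=\delta_x$ in \eqref{E:CM} and differentiating $\int\psi\,d\mu_t$ at $t=0$ gives $\Delta\sfd_x^2\le2N+C\sfd_x$.

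Let $\mathcal S$ be the algebra of smooth functions of finitely many $\sfd_x^2$. Discrete convolutions can be built with partitions of unity in $\mathcal S$, and they converge weakly in $W^{1,2}_{loc}$. Hence $\mathcal S$ is dense, and the differentials of the $\sfd_x^2$ span the cotangent bundle.

\begin{definition}
A \emph{model of rank $n$} is a proper geodesic metric measure space $(Y,\sfd,\mm)$ with a $1$-Lipschitz map $\f:Y\to\R^n$ such that:
\begin{itemize}
\item[(M1)] $\mm(B(x,R))\le(R/r)^N\mm(B(x,r))$ for $r\le R$.
\item[(M2)] If $\mu_0\le A\mm$ and $\mu_1$ have bounded support, some optimal dynamical plan between them has $\mu_t\le(1-t)^{-N}A\mm$. If also $\mu_1\le A\mm$, some such plan has $\mu_t\le2^NA\mm$.
\item[(M3)] $\f$ is a chart on all of $Y$, and the differential $Du=(D_1u,\dots,D_nu)$ satisfies $|Du|=\Lip u$ a.e.
\item[(M4)] $\Delta\f_i=0$, and $\Delta\sfd_x^2\le2N$ for every $x$.
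\end{itemize}
\end{definition}

We put $D_v=v\cdot D$. On a model $\Delta\f_1^2=2$, so the potential theory of \cite{BB} applies to functions with $\Delta u\le A$ after subtracting $A\f_1^2/2$. We use the comparison principle, the local boundedness of subsolutions, the H\"older continuity of harmonic functions, and the stability of $\Delta u\le A$ under infima. Moreover, if $B$ has radius $r$, $u\ge0$ and $\Delta u\le A$ on $4B$, then
\begin{gather}
\fint_Bu\le C\big(\inf_Bu+Ar^2\big),\label{E:Har}\\
\int_{B\cap\{u<\nu\}}|Du|^2\le C\Big(A+\frac\nu{r^2}\Big)\int_{2B}(\nu-u)_+\qquad(\nu>0),\label{E:Cac}
\end{gather}
with $C=C(N)$.

Choose the charts $\f$ of $X$ to be linear combinations of functions $\sfd_x^2$. Call a point of a chart \emph{good} if it is a density point of the chart, a Lebesgue point of the Gram matrix of $\nabla\f$, and a point of finite upper density of $|\Delta\f|$ with respect to $\mm$. Almost every point is good. When rescaling at a good point, we first change $\f$ linearly so that the Gram matrix there is the identity.

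\begin{proposition}\label{P:comp}
Let $(Y_j,y_j,\f^j)$, with $\f^j(y_j)=0$ and $\mm_j(B(y_j,1))=1$, be models of rank $n$, or blow-ups of $X$ at a good point of an $n$-dimensional chart. A subsequence converges to a model of rank $n$. Each $\psi\in\mathcal S$ is the limit of its natural lifts $\psi_j$, and $D\psi_j\to D\psi$ strongly in $L^2_{loc}$. Sequences bounded in $W^{1,2}$ on a ball subconverge in $L^2_{loc}$, and their differentials converge weakly.
\end{proposition}

\begin{proof}
Properties (M1) and (M2) pass to a measured Gromov--Hausdorff limit $Y$. Let $u$ be a linear combination of the $\f_i$ and of functions $\sfd_x^2$, with lifts $u_j$. The measures $|\Delta u_j|$ are locally uniformly bounded. Let $G_1,G_2$ be weak limits of $|\nabla u_j|$ and $|\nabla u_j|^2$. Fix a point $x$ that is a Lebesgue point of $G_1$, $G_2$ and $\Lip u$, and at which the limit of $|\Delta u_j|$ has finite density. Put $L=\Lip u(x)$.

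\step1 $L^2\le G_2(x)$. Let $B$ be a small ball around $x$, and let $y_s$ minimize $u+\sfd_y^2/2s$. As $s\to0$, for a.e.\ $y$ we have $\sfd(y,y_s)/s\to\Lip u(y)$ and $(u(y)-u(y_s))/s\to\Lip u(y)^2$, see \cite{LV}. Let $\mu_0$ be the normalized measure of $B$, and $\mu_1$ its image under $y\mapsto y_s$. Then $W_2(\mu_0,\mu_1)\le s(L+o(1))$, and the mean of $u$ drops by $s(L^2+o(1))$. Here $o(1)\to0$ as $s\to0$ and then $B$ shrinks.

Approximate $\mu_0,\mu_1$ in $Y_j$, join the approximations by (M2), and pass to a limit plan. Fix $\tau\in(0,1)$. By the density bound and the Lebesgue property, the drop of $u$ during $[\tau,1]$ is at most $(1-\tau)s(L^2+o(1))$. So the drop during $[0,\tau]$ is at least $\tau s(L^2-o(1))$. Computed in $Y_j$, the latter drop is at most
\[
\tau s(L+o(1))(1-\tau)^{-N/2}\big(G_2(x)+o(1)\big)^{1/2}.
\]
Let $\tau\to0$.

\step2 $G_2(x)\le LG_1(x)$. Applying (M2) to tiny balls gives $|u(y)-u(y')|\le L\sfd(y,y')+o(r)$ on $B(x,r)$. So for large $j$ there are $L$-Lipschitz functions $h_j$ with $|u_j-h_j|\le o(r)$ on that ball. Test $\Delta u_j$ with $\zeta(u_j-h_j)$, where $\zeta$ is a cutoff at scale $r$. We obtain $\int\zeta G_2\le L\int\zeta G_1+o(\mm(B(x,r)))$, which proves the claim.

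\step3 Since $G_1^2\le G_2$, we get $G_1^2=G_2=(\Lip u)^2$. Thus $|\nabla u_j|\to\Lip u$ strongly. Polarization shows that $Y$ is infinitesimally Hilbertian and that scalar products of gradients of such functions converge strongly. Hence the identities $\langle\nabla\f_i,\nabla\f_k\rangle=\delta_{ik}$ and $|\nabla u|^2=\sum_i\langle\nabla u,\nabla\f_i\rangle^2$ hold on $Y$. This gives (M3), and with (M2) it shows that $\f$ is $1$-Lipschitz. Property (M4) follows by testing with $\mathcal S$. The last assertion follows from the uniform Poincar\'e inequality, the characterization of $W^{1,2}$ in \cite{FHK}, and integration by parts against $\mathcal S$.
\end{proof}

\section{Lines}\label{S:lines}

Let $v\in\R^n$ be a unit vector. A \emph{$v$-line} in a model is a $1$-Lipschitz curve $\ell:\R\to Y$ with $\f(\ell(t))=\f(\ell(0))+tv$. The goal of this section is the following result.

\begin{proposition}\label{P:lines}
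Every $x\in Y$ lies on exactly one $v$-line $t\mapsto\Phi_v^tx$ with $\Phi_v^0x=x$. The flows $\Phi_v^t$ preserve $\mm$. They are jointly continuous in $(v,t,x)$, also along converging sequences of models, and they are locally H\"older in $x$, uniformly for bounded $t$.
\end{proposition}

\begin{proof}
\step1 Uniqueness. Put
\[
c_t(y,x)=\frac{\sfd(x,y)^2}{2t}-v\cdot(\f(x)-\f(y))+\frac t2\ \ge\ \frac{(\sfd(x,y)-t)^2}{2t}.
\]
We claim that
\begin{equation}\label{E:Hol}
c_1(y,x),\ c_1(y',x)\le\nu\le\tfrac12\quad\Longrightarrow\quad\sfd(y,y')\le C\nu^\theta
\end{equation}
for some $C,\theta>0$ depending only on $N$.

The functions $E=c_t(y,\cdot)$ and $E'=c_t(y',\cdot)$ satisfy $\partial_tE+D_vE+\frac12|DE|^2=0$ and $\Delta E\le N/t$. Suppose $y\ne y'$. Put $t_0=\sfd(y,y')/8$ and $\nu_k=\kappa^{-k}t_0/2$, with $\kappa=\kappa(N)$ large. Set
\[
M_k(t)=\int(1-E/\nu_k)_+(1-E'/\nu_k)_+\,d\mm .
\]
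The triangle inequality gives $M_k(t_0)=0$. Since $D_v$ is divergence free,
\[
M_k'(t)\le\frac1{2\nu_k}\int_{\{E<\nu_k,\,E'<\nu_k\}}|DE|^2+|DE'|^2 .
\]
Cover the domain of integration, with bounded overlap, by balls $B$ of radius $\sqrt{\nu_kt}$ centred in it. By \eqref{E:Cac} each ball contributes at most $C\mm(B)/t$. By \eqref{E:Har}, both $E$ and $E'$ are at most $\nu_{k-1}/2$ on half of $B$. Hence $M_k'\le CM_{k-1}/t$, and
\[
M_k(1)\le\frac{(C\log(1/t_0))^k}{k!}\,\mm(B(x,5)).
\]
On the other hand, if $\nu\le\nu_{k+1}$, then \eqref{E:Har} and (M1) give $M_k(1)\ge C^{-1}\nu_{k+1}^{N/2}\mm(B(x,5))$. Therefore $k\le C\log(1/t_0)$, and \eqref{E:Hol} follows.

After scaling, and using also $-v$, \eqref{E:Hol} gives uniqueness of lines and their H\"older dependence on $x$.

\step2 Existence. Let $\zeta$ be a cutoff equal to $1$ on a large ball. The metric current $T(f,g)=\int\zeta fD_vg\,d\mm$ is normal, has mass measure $\zeta\mm$, and has no boundary inside the ball. It is acyclic, because $T(1,v\cdot\f)$ equals its mass.

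By \cite{PS}, such a current is a superposition of arcs with no cancellation of mass or of boundary. The same equality forces almost every arc to be a segment of a $v$-line, and the arcs end outside the ball. The Arzel\`a--Ascoli theorem now gives a line through every point. Since $\zeta\mm$ is the average of the length measures of the arcs, $\Phi_v^t$ preserves $\mm$. Joint continuity follows from uniqueness and compactness.
\end{proof}

Write $\Phi_{tv}=\Phi^t_v$ and $\Phi^t_i=\Phi^t_{e_i}$, and let $F=\f^{-1}(0)$. The map $(z,y)\mapsto\Phi_zy$ is a homeomorphism $\R^n\times F\to Y$. Thus $F$ is connected and locally arcwise connected, and its covering dimension is
\begin{equation}\label{E:dim}
\dim F=\dim Y-n.
\end{equation}
The measure $\mm$ disintegrates over the Lebesgue measure of $\R^n$ into measures on the fibres, and every $\Phi_z$ maps these measures to each other. If $F$ is a point, any two points lie on a line and $\f$ is an isometry. In that case we call $Y$ \emph{flat}.

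\section{Functions invariant under the flows}\label{S:inv}

The goal of this section is the following proposition, which holds for every $N$. It is not a direct consequence of the Poincar\'e inequality, since $h$ is not known to be a Sobolev function.

\begin{proposition}\label{P:inv}
Let $Y$ be a model of rank $n\le2$. Let $h$ be a locally H\"older function on an open set $\Omega$. If $h$ is constant along all segments of $e_i$-lines in $\Omega$, $i\le n$, then $h$ is locally constant.
\end{proposition}

We first show that \eqref{E:Cac} can be localized by a function adapted to the orthogonal direction.

\begin{lemma}\label{L:loc}
There is $C=C(N)$ such that for all $A,\ve>0$ there is $\delta>0$ with the following property. Let $B$ be a unit ball in a model of rank two. Let $U,U'\ge0$ be Lipschitz on $20B$, with
\[
\Delta U\le2N,\quad\Delta U'\le A,\quad|D_1U|\le\delta|DU|^2,\quad|D_2U'|\le\delta|DU'|^2 .
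\]
Then
\[
\int_{B\cap\{U'=0,\,U<1\}}|DU|^2\le C\int_{2B\cap\{U'<1\}}(1-U)_++\ve\,\mm(B).
\]
\end{lemma}

\begin{proof}
Consider a sequence of counterexamples with $\delta_j\to0$ and $\mm_j(B_j)=1$. By \eqref{E:Cac}, the functions $u_j=(1-U'_j)_+$ subconverge to some $u\in W^{1,2}(3B)$ with $D_2u=0$. The sets $K_j=\bar B_j\cap\{U_j'=0\}$ subconverge to a compact set $K$. By \eqref{E:Har}, $\fint_{B(x,r)}(1-u)\le CAr^2$ for $x\in K$. So the fine discrete convolutions of $u$ are at least $3/4$ on $K$.

By Mazur's lemma, for any $\ve'>0$ a convex combination $\xi\in\mathcal S$ of them is $\ve'$-close to $u$ in $W^{1,2}(2B)$. For large $j$, its lifts are uniformly Lipschitz, are at least $1/2$ on $K_j$, and satisfy $\|\xi_j-u_j\|_2+\|D_2\xi_j\|_2\le3\ve'$.

Test $\Delta U_j\le2N$ with $\zeta^2\xi_j^2(1-U_j)_+$, where $\zeta$ is a cutoff for $B_j$ in $2B_j$. This gives
\[
\int_{\{U_j<1\}}\zeta^2\xi_j^2|DU_j|^2\le C\int_{2B_j}\xi_j^2(1-U_j)_++C\int_{2B_j\cap\{U_j<1\}}|DU_j\cdot D\xi_j| .
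\]
By \eqref{E:Cac}, the last integral is at most $C(\delta_j\Lip\xi_j+\ve')$. For small $\ve'$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:inv}]
Write $\omega_r(x)=\osc_{B(x,r)}h$, and suppose the statement fails.

\step1 Reduction. Choose a ball $B$ with $2B\Subset\Omega$ such that $h$ is non-constant on $\frac12B$ and $\alpha$-H\"older on $2B$. The quantity $m(r)=\sup_x\sfd(x,B^c)\,\omega_r(x)$ lies between $r/C$ and $Cr^\alpha$ for small $r$. So there are $r_j\to0$ with $m(r)\le2(r/r_j)^{\alpha/2}m(r_j)$ for $r\le r_j$.

Almost maximizing points $x_j$ satisfy $\sfd(x_j,B^c)/r_j\to\infty$. Rescale at $x_j$ by $r_j$, divide $h-h(x_j)$ by $\omega_{r_j}(x_j)$, pass to the limit, and compose with $\arctan$. After renaming $\alpha$, we may therefore assume that $\Omega=Y$ and that $h$ is bounded, non-constant and globally $\alpha$-H\"older.

Fix $o\in Y$ and a large exponent $q$, to be chosen. Put $\mathfrak n=e^{-\sfd_o}\mm$ and $\Lambda(r)=\|\omega_r\|_{L^q(\mathfrak n)}$. Then $0<\Lambda(r)\le Cr^\alpha$. Chaining and doubling give $\Lambda(2r)\le C\Lambda(r)$ for $r\le1$. Hence there are new radii $r_j\to0$ such that, with $\Lambda_j=\Lambda(r_j)$ and for each fixed $\lambda_0$,
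\begin{equation}\label{E:peak}
\Lambda(\lambda r_j)\le C(\lambda_0)\lambda^{\alpha/2}\Lambda_j\qquad\text{for }\lambda\le\lambda_0\text{ and large }j.
\end{equation}

\step2 Potentials. Fix $i\le n$. For $s,a\in\R$ put $t=\f_i-s$, and on $\{t>0\}$ define
\[
E=\sfd\big(\cdot,\{\f_i=s,\ h\le a\}\big)-t .
\]
Then $E\ge0$, $D_iE=-\frac12|DE|^2$ and $\Delta E\le N/t$. By invariance, $E=0$ on $\{h\le a\}$. Define
\[
R_\nu(s,x)=h(x)-\min\{h(y):\f_i(y)=s,\ \sfd(x,y)\le t+\nu\}\ge0 .
\]
Thus $E\le\nu$ exactly when $a\ge h-R_\nu$. With $\chi=(1-E/\nu)_+$ and $W=(h-a)_+^{q-1}$ we get
\begin{equation}\label{E:R}
R_{\nu/2}^q/2q\le\int W\chi\,da\le R_\nu^q/q .
\end{equation}

Let $A$ be a large constant, and put
\[
\vartheta(t)=1+1/t,\qquad\kappa(t)=t^{-A}e^{-At},\qquad\rho(t)=\sqrt{\nu\min(t,1)} .
\]
For small $\nu$ and $t\ge t_*:=(100A)^2\nu$, we have $\rho(t)\le\min(t,1)/100A$. So $\vartheta$, $\kappa$ and $e^{-\sfd_o}$ vary by a bounded factor, independent of $A$, on balls of radius $20\rho(t)$. Let $\sigma(t)$ increase linearly from $0$ at $2t_*$ to $1$ at $3t_*$. Integrating against $\kappa(t)\,d\mathfrak n\,da\,ds$, set
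\[
J=\int\sigma\vartheta W\chi,\qquad
\mathcal F=\int\sigma W1_{\{E<\nu\}}\frac{|DE|^2}{\nu},\qquad
I=\frac1\nu\int_{\{t_*\le t\le4t_*\}}W\chi .
\]
Since $W$ and $\mm$ are $\Phi_i$-invariant, $\int WD_i(\sigma\chi\kappa e^{-\sfd_o})\,d\mm=0$. As $\kappa'=-A\vartheta\kappa$, this gives
\begin{equation}\label{E:flux}
(A-1)J\le\mathcal F+I .
\end{equation}
Also $I\le C\nu^{-A}\Lambda(C\nu)^q$ by \eqref{E:R}.

\step3 A first estimate. For each $s$, cover $\{t\ge2t_*\}$ with bounded overlap by balls $B$ of radius $\rho(t)$, and put $\omega_B=\osc_{2B}h$. For $x,x'\in2B$,
\begin{equation}\label{E:W}
W(x)\le3W(x')+C_q\,\omega_B^{q-1}1_{\{|h(x')-a|\le q\omega_B\}} .
\end{equation}
Together with \eqref{E:Cac} this gives
\begin{equation}\label{E:ball}
\iint_BW1_{\{E<\nu\}}\frac{|DE|^2}\nu\,d\mm\,da\le C\vartheta\iint_{2B}W\chi\,d\mm\,da+C_q\vartheta\,\omega_B^q\,\mm(B),
\end{equation}
where $C=C(N)$. Summing over the balls and integrating in $s$,
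\[
\mathcal F\le C_0(J+I)+C_q\int_{t_*}^\infty\vartheta\kappa\,\Lambda(C\rho(t))^q\,dt,\qquad C_0=C_0(N).
\]
We take $C_0$ large enough to serve in Step 4 too. Now choose $A=C_0+2$ and then $q>4A/\alpha$. For $\nu=\lambda^2r_j^2$ with fixed $\lambda\le\lambda_0$, \eqref{E:peak} gives $I=o(\Lambda_j^q)$ as $j\to\infty$. Then \eqref{E:flux} yields
\begin{equation}\label{E:first}
J\le C\big(\lambda^{\alpha q/2}+o(1)\big)\Lambda_j^q .
\end{equation}
This holds for each $i\le n$, and for $-h$ as well as for $h$. The last terms of \eqref{E:ball} coming from balls with $t\le\tau$ contribute at most $C\tau^{\alpha q/4-A}\Lambda_j^q$.

\step4 The improvement. Let $i=1$ and $\nu=\lambda_0^2r_j^2$, and fix $\tau,\eta\in(0,1)$. We improve \eqref{E:ball} on balls with $t\ge\tau$. Suppose first that $n=2$.

If $a<\inf_{2B}h-q\omega_B$, the last term of \eqref{E:W} vanishes, and we argue as before. The other relevant values of $a$ fill an interval of length at most $(q+1)\omega_B$. For these write
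\[
W=\int_a^\infty1_{\{h\ge b\}}\,d(b-a)^{q-1}.
\]
Choose $s'$ with $\f_2-s'\in[1,2]$ on $20B$. Let $E'$ be the potential of Step 2 for the direction $e_2$, the function $-h$, the level $-b$ and the parameter $s'$. Let $R'$ be the corresponding function $R_{\eta^2\nu/2}(s',\cdot)$. Then $E'=0$ on $\{h\ge b\}$, and $\{E'<\eta^2\nu/2\}\subset\{h+R'\ge b\}$.

After rescaling $B$ to unit radius, Lemma \ref{L:loc} applies to $U=E/\nu$ and $U'=2E'/\eta^2\nu$, with $\delta\le\sqrt{\nu/\tau}\to0$. Integrating in $b$, we obtain
\[
\int_BW1_{\{E<\nu\}}\frac{|DE|^2}\nu\le C\vartheta\int_{2B}(h+R'-a)_+^{q-1}\chi+o(1)\,\vartheta\,\omega_B^{q-1}\mm(B).
\]
As in \eqref{E:W}, $(h+R'-a)_+^{q-1}\le3W+C_q(R')^{q-1}1_{\{|h-a|\le qR'\}}$. So the last term of \eqref{E:ball} can be replaced by
\[
C_q\vartheta\int_{2B}(R')^q\,d\mm+o(1)\,\vartheta\,\omega_B^q\,\mm(B).
\]
Average over the admissible $s'$, and apply \eqref{E:R} and \eqref{E:first} in the direction $e_2$ with $\lambda=\eta\lambda_0$. The result is
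\[
J\le\big(C\tau^{\alpha q/4-A}+C_\tau\eta^{\alpha q/2}+o(1)\big)\Lambda_j^q .
\]
If $n=1$, the same bound holds with $R'=\omega_{\eta r_j}$. Indeed, the last display in the proof of Lemma \ref{L:loc} applies directly to $\xi=(1-\sfd(\cdot,\{h\ge b\})/\eta r_j)_+$, since there is no second derivative $D_2$. In both cases $J=o(\Lambda_j^q)$, for $h$ and for $-h$.

\step5 Conclusion. Let $B$ have radius $r_j$, with $t\in[1,2]$ on $4B$. For $a=\min_{\bar B}h$, the potential $E$ vanishes somewhere on $\bar B$. By \eqref{E:Har}, if $\lambda_0=\lambda_0(N)$ is large, then $R_{\nu/2}\ge h-\min_{\bar B}h$ on three quarters of $B$. The analogous statement holds for $-h$. So $\osc_Bh$ is at most the sum of the two functions $R_{\nu/2}$ on half of $B$. By \eqref{E:R} and Step 4, $\Lambda(r_j/2)^q=o(\Lambda_j^q)$. This contradicts $\Lambda(r_j)\le C\Lambda(r_j/2)$.
\end{proof}

\section{First integrals in rank two}

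In this section $Y$ is a model of rank two, $N<5$, and $c=N-2<3$. The \emph{excess}
\[
e_x(y)=\tfrac12\big(\sfd(x,y)^2-|\f(y)-\f(x)|^2\big)
\]
satisfies $e_x\ge0$ and $\Delta e_x\le c$. We prove the following Liouville theorem.

\begin{theorem}\label{T:Liou}
Assume $\dim Y\le3$. If $g$ is harmonic on a connected open set $\Omega$ and $D_vg=0$ for some unit vector $v$, then $g$ is an affine function of $\f$.
\end{theorem}

We may take $v=e_1$. Put $p=D_2g$. The first step does not use the bound on $\dim Y$.

\begin{proposition}\label{P:H0}
The function $p$ is a.e.\ constant along a.e.\ segment of an $e_1$-line in $\Omega$.
\end{proposition}

\begin{proof}
Fix $T>0$. For a segment $\Phi_1^{[0,T]}x\subset\Omega$, let $\bar P$ and $\sigma^2$ be the mean and the variance of $t\mapsto p(\Phi_1^tx)$ on $[0,T]$. We show that, for a.e.\ such $x$,
\begin{equation}\label{E:Berg}
\big(p(\Phi_1^Tx)-\bar P\big)^2\le c\,\sigma^2 .
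\end{equation}
The same argument applies to $-e_1$. Fubini's theorem and Lemma \ref{L:real} then conclude the proof.

\step1 Fix $\eta>0$. By separability it suffices to work on a compact set $Z$ of positive measure on which $p(\Phi_1^\cdot x)$ is $\eta$-close in $L^2(0,T)$ to a fixed function $P$, and $p(\Phi_1^Tx)$ is $\eta$-close to a fixed number $P_T$. From now on $\bar P,\sigma^2$ refer to $P$. Cut $g$ off away from these segments, so that $g\in W^{1,2}(Y)$.

Let $k_s$ be the heat kernel of $\Delta$; it is symmetric and conservative and satisfies Gaussian bounds \cite{St}. Put
\[
y=\Phi_1^Tx,\qquad\pi(dx\,dz)=1_Z(x)\,\mm(dx)\,k_{\ve^2}(y,dz),\qquad w=\frac{\f(z)-\f(y)}\ve .
\]
Both marginals of $\pi$ are at most $\mm$. Since $e_x(y)=0$, $\Delta e_x\le c$ and $\Delta(\f_2-\f_2(y))^2=2$,
\begin{equation}\label{E:mom}
\int e_x(z)\,d\pi\le c\,\ve^2\mm(Z),\qquad\int w_2^2\,d\pi=2\mm(Z).
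\end{equation}
Moreover $g(z)-g(y)=\ve p(y)w_2+o(\ve)$ in $L^2(\pi)$. For Lipschitz functions this expansion is differentiability. It extends to $W^{1,2}$ because $\iint|u(z)-u(y)|^2k_s(y,dz)\,\mm(dy)\le2s\int|Du|^2$.

\step2 Fix $R$ large, and divide the plane into squares $S$ of side $\eta$ and centre $w^S$. Let $\pi^S$ be the restriction of $\pi$ to $\{w\in S,\ \sfd(y,z)\le R\ve\}$. Along a subsequence $\ve\to0$, its mass tends to some $m_S$. By (M2) there is an optimal dynamical plan $\Pi$ on $[0,T]$ between the marginals of $\pi^S$, with densities at most $2^N$.

Put $V=e_1+\ve w^S/T$ and $\beta=(\f\circ\gamma)'$. Subtracting $V\cdot(\f(z)-\f(x))$ from the cost does not affect optimality. Hence
\begin{align*}
\iint|\beta-V|^2\,dt\,d\Pi&\le\iint\big(|\dot\gamma|^2-2V\cdot\beta+|V|^2\big)\,dt\,d\Pi\\
&\le\frac1T\int\big(2e_x(z)+\ve^2|w-w^S|^2\big)\,d\pi^S .
\end{align*}
The right side is $O(\ve^2)$. By Proposition \ref{P:lines}, the plans $\Pi$ subconverge to a plan on $e_1$-lines starting in $Z$. The curves that reach the region where $g$ was cut off have mass $O(\ve^2)$, so $\iint D_1g\,dt\,d\Pi=o(\ve)$. By the density bound, $\iint|Dg(\gamma_t)-P(t)e_2|^2\,dt\,d\Pi\le\eta^2m_S+o(1)$.

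The integrals of $(g\circ\gamma)'=Dg\cdot\beta$ and of $\beta$ depend only on the marginals. Since $g(x)=g(y)$, we find
\[
\frac1\ve\iint\big(Dg(\gamma_t)-\bar Pe_2\big)\cdot(\beta-V)\,dt\,d\Pi=m_S\big((P_T-\bar P)w_2^S+O(\eta)\big)+o(1).
\]
The Cauchy--Schwarz inequality now gives
\[
m_S(P_T-\bar P)^2(w_2^S)^2\le(2\sigma^2+O(\eta))\limsup_{\ve\to0}\ve^{-2}\int e_x(z)\,d\pi^S+O(\eta)\,m_S,
\]
where we may assume that each $\limsup$ is a limit. Sum over $S$ and use \eqref{E:mom}. Letting $\eta\to0$ and then $R\to\infty$, by the Gaussian bounds, proves \eqref{E:Berg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Liou}]
By \eqref{E:dim}, the fibres have dimension at most one. A \emph{holonomy} is a composition $\Phi_{z_1}\cdots\Phi_{z_k}$ with $\sum z_i=0$. It maps each fibre to itself and preserves the fibre measure. Scaling the $z_i$ gives an isotopy to the identity. Let $\mathcal O$ be the open set of points moved by some holonomy.

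\step1 The fibres of $\mathcal O$ are one-dimensional manifolds without boundary. Let $\Sigma$ be a simple triod in a fibre $F$. An isotopy gives a map $\Sigma\times[0,1]\to F$. The middle space of its monotone-light factorization is a unicoherent Peano continuum of dimension one, hence a dendrite \cite{Wh}. Each $\Sigma\times\{s\}$ embeds in this dendrite, so the centre of $\Sigma$ is always sent to a branch point. A dendrite has only countably many branch points. Therefore the isotopy fixes the centre.

So the fibres of $\mathcal O$ contain no triods, and they are one-dimensional manifolds. Boundary points would also be fixed by isotopies, so there are none. The fibre measure has no atoms in $\mathcal O$, since an atom would have uncountably many translates in a compact set.

\step2 Fix $o\in\Omega$ and normalize $\f(o)=0$. Use the coordinates $(t,z,y)\mapsto\Phi_1^t\Phi_2^zy$, with $y\in F$. Near $o$ we have $g=G(z,y)$, and $p=p(z,y)$ by Proposition \ref{P:H0}. Define the holonomies $H_{t,z}$ by
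\[
\Phi_2^z\Phi_1^ty=\Phi_1^t\Phi_2^zH_{t,z}y .
\]
Integrating $D_2g=p$ along $e_2$-lines gives
\begin{equation}\label{E:int}
G(z',H_{t,z'}y)-G(z,H_{t,z}y)=\int_z^{z'}p(\zeta,H_{t,\zeta}y)\,d\zeta
\end{equation}
for a.e.\ $y$. Both sides are continuous in $t$ with values in $L^2_{loc}(F)$, so this holds for all small $t$, including $t=0$.

Consider $h(x)=g(\Phi_2^{-\f_2(x)}x)$. It is H\"older and $\Phi_2$-invariant near $o$, and $h(t,z,y)=G(0,H_{t,z}^{-1}y)$. If the holonomies $H_{t,z}$ preserve $G(0,\cdot)$ near $o$ for small $t,z$, then $h$ is $\Phi_1$-invariant too. In that case Proposition \ref{P:inv} shows that $G(0,\cdot)$ is constant near $o$.

\step3 We show that $g$ is locally constant along the fibres of $\mathcal O$. Otherwise choose $o\in\mathcal O$ such that $G(0,\cdot)$ is not constant on any arc around $o$. Parametrize such an arc by the fibre measure, with coordinate $u$. For small $t,z$ we then have $H_{t,z}u=u+\Theta(t,z)$, where $\Theta$ is continuous and $\Theta(t,0)=0$.

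Mollify in $u$ to obtain $\tilde G$ and $\tilde p$, with $\partial_u\tilde G(0,u_0)\ne0$ for some $u_0$ near $0$. Apply \eqref{E:int} at $(t,u_0)$ and at $(0,u_0)$, on the interval between $0$ and $z$, and subtract:
\[
\tilde G(z,u_0+\Theta(t,z))-\tilde G(z,u_0)=\int_0^z\big[\tilde p(\zeta,u_0+\Theta(t,\zeta))-\tilde p(\zeta,u_0)\big]\,d\zeta .
\]
Hence $|\Theta(t,z)|\le\big|\int_0^zk(\zeta)|\Theta(t,\zeta)|\,d\zeta\big|$ with $k\in L^1$, for small $t,z$. Gronwall's lemma gives $\Theta=0$. By Step 2, $G(0,\cdot)$ is constant near $o$, a contradiction.

\step4 Let $o\in\Omega$ be arbitrary. The path $s\mapsto H_{t,sz}y$ is either constant or runs in a fibre of $\mathcal O$. By Step 3, $G(0,\cdot)$ is constant along it for small $t,z$ and $y$ near $o$. So Step 2 applies at every point, and $g$ is locally constant on all fibres. Thus $g$ is locally a function of $\f_2$. Since $g$ is harmonic and $\mm$ disintegrates over the Lebesgue measure, this function is affine.
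\end{proof}

\section{Main result}\label{S:main}

Let $\mathcal C$ be a family of models of rank two that is closed under rescaling, change of base point and limits. Assume that $N<5$ and that every member of $\mathcal C$ has covering dimension at most $3$.

\begin{theorem}\label{T:flat}
Every $Y\in\mathcal C$ is flat.
\end{theorem}

\begin{proof}
Let $\gamma$ be a unit speed geodesic, and let $y$ be an interior point. Choose $x^-,x^+$ on $\gamma$, on opposite sides of $y$ and at distance at least $L$ from it. Put $f=\sfd_{x^-}$ and
\[
b(r)=\inf_{a\in\R,\ |v|=1}\ \frac1r\fint_{B(y,r)}|f-a-v\cdot\f| .
\]

\step1 There are $\delta_0,C>0$, depending only on $\mathcal C$, such that
\begin{equation}\label{E:decay}
b(r)+r/L\le\delta_0\quad\Longrightarrow\quad b(r/4)\le b(r)/8+Cr/L .
\end{equation}
Otherwise there is a sequence of counterexamples with $r=1$, $\beta:=b(1)\to0$ and $1/L=o(\beta)$.

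The function $U=f+\sfd_{x^+}-\sfd(x^-,x^+)$ is non-negative, vanishes at $y$, and has $\Delta U\le C/L$ near $y$. So $\fint_{B(y,1)}U\le C/L$. Let $\tilde f$ be the harmonic function on $B(y,1/2)$ with the boundary values of $f$. By comparison, $f-U-C/L\le\tilde f\le f+C/L$.

Let $a,v$ be optimal for $b(1)$, and put $G=(f-a-v\cdot\f)/\beta$. The harmonic functions $(\tilde f-a-v\cdot\f)/\beta$ are bounded in $L^1$. They subconverge on $B(y,0.4)$ to a bounded harmonic function $g$ on a member of $\mathcal C$. On that ball $G\to g$ in $L^1$, and $G\ge-C$.

Since $|Df|=1$, we have $D_vG=-\frac\beta2|DG|^2$. Applying \eqref{E:Cac} to $G+C$ shows that $D_v\min(G,M)\to0$ in $L^1_{loc}$ for every $M$. Hence $D_vg=0$. By Theorem \ref{T:Liou}, $g=a'+w\cdot\f$ with $w\perp v$. The unit vector $(v+\beta w)/|v+\beta w|$ then gives $b(1/4)=o(\beta)$, a contradiction.

\step2 Call $y$ \emph{regular} if $b(r)+r/L<\delta_1$ for some choice of $x^\pm,L,r$, where $\delta_1$ is small compared with $\delta_0$. Regularity is an open condition along $\gamma$.

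Iterating \eqref{E:decay} gives $b(r)\le Cr$, uniformly at the points $\gamma(t)$ near a regular point. Comparing consecutive scales, the optimal vectors converge to a unit vector $v(t)$, which is Lipschitz in $t$. Local boundedness of subsolutions upgrades the estimate in the mean to a one-sided pointwise bound:
\begin{equation}\label{E:low}
f(z)\ge f(\gamma(t))+v(t)\cdot\big(\f(z)-\f(\gamma(t))\big)-C\sfd(z,\gamma(t))^2
\end{equation}
for $z$ near $\gamma(t)$. Taking $z=\gamma(t-r)$ shows that $(\f\circ\gamma)'=v$.

\step3 We show that $v$ is constant near a regular point. Let $x=\gamma(0)$ be regular. For small $t>0$ let $\bar v$ be the mean of $v$ on $[0,t]$, and put
\[
Q(t)=\int_0^t|v-\bar v|^2=t(1-|\bar v|^2).
\]
Then $Q'(t)=|v(t)-\bar v|^2$ and $Q(t)\le Ct^3$. Fix $\max(c,0)<c_1<c_2<3$. We claim that $Q'\le c_2Q/t$ for all small $t$. Then $Q/t^{c_2}$ is non-increasing and tends to $0$ as $t\to0$, so $Q=0$.

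Suppose the claim fails for arbitrarily small $t$; at such $t$ we have $Q(t)>0$. Put $y=\gamma(t)$ and $\rho^2=tQ(t)=2e_x(y)$. Rotate so that $v(t)=e_1$, and define
\[
P=t(v(t)-\bar v)/\rho,\qquad Z=(\f-\f(y))/\rho,\qquad u=e_x/\rho^2 .
\]
Then $|P|^2>c_2$. The identity $2(1-\bar v_1)=|v(t)-\bar v|^2+Q/t$ gives $P_1=o(|P|)$ as $t\to0$. After a reflection, $P_2>0$.

Divide the distance by $\rho$. Then $u\ge0$, $u(y)=1/2$ and $\Delta u\le c$. Since $\sfd_x\ge f-f(x)$, squaring \eqref{E:low} gives, on every fixed ball around $y$,
\[
u\ge\tfrac12+P_2Z_2-\tfrac12Z_2^2-o(|P|).
\]
Choose $z_+>0$ small, and then $z_-$ slightly less than $-1/\sqrt{c_1}$. We can arrange that $\psi(z)=\frac{c_1}2(z-z_-)^2$ satisfies
\[
\psi(0)>\tfrac12,\qquad\psi(z_+)<\tfrac12+\sqrt{c_2}\,z_+-\tfrac12z_+^2 .
\]
For a small fixed $\eta>0$, the function $w=\psi(Z_2)-\eta\,\sfd_y^2$ has $\Delta w\ge c$. Fix $R$ with $\eta R^2\ge\psi(z_+)$. For small $t$, we have $w\le u$ on the boundary of $\{z_-<Z_2<z_+\}\cap B(y,R)$. The comparison principle gives $\psi(0)=w(y)\le u(y)=1/2$, a contradiction.

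\step4 Suppose that $Y$ is not flat. Then for some $x$ the function $1-|\f-\f(x)|/\sfd_x$ does not vanish identically on the connected set $Y\setminus\{x\}$. It vanishes along lines, so it takes arbitrarily small positive values. After rescaling, there is a geodesic $\gamma$ of length $2$, from $x^-$ to $x^+$, with
\[
0<\delta:=2-|\f(x^+)-\f(x^-)|
\]
as small as we please.

Let $v$ be the direction of $\f(x^+)-\f(x^-)$. The function $f-v\cdot(\f-\f(x^-))$ is non-negative, and at most $\delta$ at the midpoint of $\gamma$. By \eqref{E:Har}, $b(r)\le C(\delta/r+r)$ there. So the midpoint is regular, and by Step 3 $\gamma$ coincides with a line near it.

Take a maximal interval on which $\gamma$ coincides with that line. Suppose one of its endpoints is interior to $\gamma$. Choosing $x^-$ in the straight part, and reversing $\gamma$ if needed, the same estimate with $\delta=0$ shows that this endpoint is regular. Step 3 then contradicts maximality. So $\gamma$ is a segment of a line, which contradicts $\delta>0$.
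\end{proof}

Theorem \ref{T:main} is the case $k=3$ of the following statement.

\begin{theorem}\label{T:chart}
Let $k$ be an integer such that $N<k+1$, or such that the bounded subsets of $X$ have Nagata dimension at most $k$. The conclusion of Theorem \ref{T:main} holds on an $n$-dimensional chart of $X$ in each of the following cases:
\[
\text{\rm(a) }n\ge k;\qquad\text{\rm(b) }n=1;\qquad\text{\rm(c) }n=2,\ k\le3,\ N<5 .
\]
\end{theorem}

\begin{proof}
Charts of dimension zero do not occur, since $\Lip\sfd_x=1$. Fix a good point $x$. Let $\mathcal C$ be the smallest closed family of models that contains the blow-ups at $x$.

Every $Y\in\mathcal C$ has $\dim Y\le k$. In the first case this holds because (M1) bounds the Hausdorff dimension by $N$. In the second it holds because a Nagata bound with a fixed constant is scale invariant and passes to limits, and because it bounds the covering dimension \cite{LS}.

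In case (a), \eqref{E:dim} shows that the connected fibre $F$ is a point. In case (b), fix $o\in F$ and apply Proposition \ref{P:inv} to $y\mapsto\sfd(o,\Phi_{-\f(y)}y)$; again $F$ is a point. In case (c), apply Theorem \ref{T:flat}.

So every blow-up at $x$ is flat, and its measure is translation invariant. In particular $|\f(y)-\f(x)|/\sfd(x,y)\to1$ as $y\to x$, for the chart normalized at $x$. This holds at a.e.\ $x$. Hence the chart splits, up to a null set, into countably many Borel pieces on which $\f$ is bi-Lipschitz. Finally, the push-forward of $\mm$ under a Cheeger chart is absolutely continuous with respect to the Lebesgue measure \cite{DMR}. Therefore $\mm\ll\mathcal H^n$ on each piece.
\end{proof}

\appendix
\section{A lemma on real functions}

For affine functions equality holds below with $c=3$. This corresponds to the Heisenberg group.

\begin{lemma}\label{L:real}
Let $c<3$, and let $P\in L^2_{loc}$ on an open interval. Denote by $m_{ab}$ and $\sigma^2_{ab}$ the mean and the variance of $P$ on $[a,b]$. If
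\[
(P(a)-m_{ab})^2\le c\,\sigma_{ab}^2,\qquad(P(b)-m_{ab})^2\le c\,\sigma_{ab}^2
\]
for a.e.\ $a<b$, then $P$ is a.e.\ constant.
\end{lemma}

\begin{proof}
We may assume $c\ge1$. By continuity, the inequalities hold for all $a<b$ if $P(a)$ and $P(b)$ are replaced by any essential cluster values of $P$ at $a$ and $b$. So $P$ is locally bounded, and at each $L^2$-Lebesgue point its only cluster value is its Lebesgue value.

The derivative of $(b-a)\sigma_{ab}^2$ in $b$ is $(P(b)-m_{ab})^2$, and similarly in $a$. By Gronwall's lemma, $P$ is constant if it is constant on some interval. Suppose it is constant on none, and fix a compact interval $I$. Put
\[
\eta=\min\Big(\frac1{4c}-\frac1{12},\frac5{192}\Big),\qquad k(x)=\Big(x^2-x+\frac16-\eta\Big)1_{(0,1)}(x).
\]
Since $\int k=-\eta$, Fubini's theorem gives
\begin{equation}\label{E:Fub}
\int_\ve^1\frac{dL}{L^2}\int_\R ds\int_Ik\Big(\frac{P(t)-s}L\Big)\,dt=-\eta|I|\log\frac1\ve .
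\end{equation}
We bound the left side from below. Up to a null set, $\{t\in I:s<P(t)<s+L\}$ is the open set of those $t$ whose cluster values all lie in $(s,s+L)$. Split it into components $J$.

\emph{Components that reach $\partial I$.} Their lengths tend to $0$ uniformly as $L\to0$. They occur only for $s$ in two intervals of length $L$. So they contribute $o(\log(1/\ve))$.

Each endpoint of any other component has a cluster value that is \emph{low} ($\le s$) or \emph{high} ($\ge s+L$).

\emph{Both endpoints are low.} For fixed $s$, the interval $J$ remains such a component for all larger $L$. Let $L_0\ge\ve$ be the infimum of the relevant values of $L$, and put $x=(P-s)/L_0$. Then
\[
\int_{L_0}^\infty k\Big(\frac{P-s}L\Big)\frac{dL}{L^2}=\frac{2x^2-3x+1-6\eta}{6L_0}.
\]
Let $m$ be the mean of $x$ on $J$. The hypothesis at an endpoint gives $\fint_Jx^2\ge\frac43m^2$. So the mean of the numerator is at least $\frac83m^2-3m+1-6\eta\ge\frac5{32}-6\eta\ge0$. The range $L>1$, which we have added, contributes $O(|I|)$ in total, because $P-1\le s\le P$ on $J$. Hence these components contribute at least $-C|I|$.

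\emph{Both endpoints are high, and they are not both low.} This case is symmetric, with $s+L$ kept fixed.

\emph{One endpoint is low and the other is high.} Let $m$ and $\sigma^2$ be the mean and the variance of $x=(P-s)/L$ on $J$. Then $\sigma^2\ge\max(m,1-m)^2/c\ge1/4c$. Therefore
\[
\fint_Jk(x)=\sigma^2+\Big(m-\frac12\Big)^2-\frac1{12}-\eta\ge0 .
\]

Altogether the left side of \eqref{E:Fub} is at least $-o(\log(1/\ve))$, a contradiction.
\end{proof}

\end{document}
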